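\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{claim}[defn]{Claim}
\newtheorem{rk}[defn]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[Soliton models for Lagrangian mean curvature flow]{Soliton models for the singularities of Lagrangian mean curvature flow}
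\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension, each singularity of a rational zero-Maslov Lagrangian mean curvature flow admits a smooth non-flat blow-up limit which is either a special Lagrangian or a translating soliton. Nothing is assumed about the tangent flows. The proof bounds a frequency function on ancient solutions, which leads to an optimal growth rate and to a trace at infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}

A \textit{Lagrangian mean curvature flow} is a family $F:L^n\times[0,T)\to X$ of Lagrangian immersions which solves
\begin{equation*}
\partial_tF=\bH,
\end{equation*}
where $\bH$ is the mean curvature vector. The ambient space $(X,J,\omega)$ will be either $\CC^n$ or a compact K\"ahler-Einstein manifold of complex dimension $n$, and we write its Ricci form as $\kappa\omega$. In such spaces, mean curvature flow preserves the class of closed Lagrangians \cite{Smo-Can}. We call the flow \textit{Hamiltonian} if there is a real-valued function $\theta$ such that
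\begin{equation}\label{eq:ham}
\bH=J\nabla\theta,\qquad(\partial_t-\Delta)\theta=\kappa\theta.
\end{equation}
For closed $L$, it suffices that the first equation can be solved at $t=0$. When $X$ is Calabi-Yau, this is the \textit{zero-Maslov} condition and $\theta$ is the Lagrangian angle. A Lagrangian immersion is \textit{rational} if the symplectic areas of the discs in $X$ bounded by images of loops in $L$ form a discrete subset of $\RR$.

By a \textit{soliton} we mean a complete Lagrangian immersion in $\CC^n$ which satisfies
\begin{equation}\label{eq:soliton}
\bH=v^{\perp}
\end{equation}
for a constant vector $v\in\CC^n$. If $v=0$, it is a \textit{special Lagrangian} and does not move under the flow. If $v\neq0$, it is a \textit{translator} and moves with velocity $v$. The basic examples are the Lawlor necks \cite{Law} in the first case, and the grim reaper curve and the translators of Joyce-Lee-Tsui \cite{Joy-Lee-Tsu} in the second.

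Thomas-Yau \cite{Tho-Yau} proposed to use zero-Maslov flows to construct special Lagrangians. Neves \cite{Nev-Fin} showed that singularities occur in abundance, so that such a construction requires a description of the regions of high curvature. Tangent flows alone do not provide one. By the work of Wang \cite{Wan} and Neves \cite{Nev-Zer}, these singularities are never of Type I, and their tangent flows are static unions of special Lagrangian cones. Such a union may be nothing more than a plane with multiplicity. To see the geometry of the singularity, one has to rescale by the second fundamental form, which produces an ancient solution with no apparent self-similarity.

In his extension of the Thomas-Yau program, Joyce \cite[Section 3]{Joy} describes two classes of singularities. The first is modeled on exact special Lagrangians in $\CC^n$ and the second on exact translators. The question we address is whether every singularity has a model of one of these two kinds.

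For curves, Angenent \cite{Ang} and Altschuler \cite{Alt} found a grim reaper at Type II singularities. For hypersurfaces, translators are obtained from Hamilton's Harnack inequality \cite{Ham}, which requires convexity. In the Lagrangian case with $n\geq2$, the results that we know of assume either a symmetry or a specific blow-down. Wood \cite{Woo} and Madnick-Wood \cite{Mad-Woo} identify special Lagrangian models for almost calibrated flows of cohomogeneity one. Lambert-Lotay-Schulze \cite{Lam-Lot-Sch} classify exact almost calibrated ancient solutions whose blow-down is a pair of transverse planes, and the corresponding singularities of surfaces are analysed in \cite{LSS-Neck}. Closest to this paper is the theorem of Lotay-Schulze-Sz\'ekelyhidi \cite{LSS-Anc}: under natural assumptions, an exact ancient solution is a translator if its blow-down consists of two planes which meet along a line and have different Lagrangian angles.

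\subsection{Main results}

We answer the question affirmatively for rational Lagrangians, in all dimensions and for arbitrary tangent flows. A point $x\in X$ is called \textit{singular} if it is a limit of points $F(p_i,t_i)$ along which the second fundamental form $A$ is unbounded.

\begin{theo}[A soliton model at every singularity]\label{theo-main}
Let $F:L^n\times[0,T)\to X$, $T<+\infty$, be a Hamiltonian Lagrangian mean curvature flow of a closed connected manifold. Assume that $F(\cdot,0)$ is rational, or that $L$ is the $2$-sphere. Let $x\in X$ be a singular point. Then there is a sequence $(p_i,t_i)$ with
$$t_i\to T,\qquad F(p_i,t_i)\to x,\qquad Q_i:=|A|(p_i,t_i)\to+\infty,$$
such that the parabolic rescalings of the flow by $Q_i$, based at $(p_i,t_i)$, converge smoothly to a non-flat special Lagrangian or to a non-flat translator in $\CC^n$. This limit is exact and properly immersed, and its second fundamental form, Lagrangian angle and area ratios are bounded.
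\end{theo}

Rationality is a usual hypothesis in this subject, see \cite{Nev-Zer,LSS-Neck}. It holds for instance for exact Lagrangians in $\CC^n$, and when $[\omega]$ is a rational class and $b_1(L)=0$. It is automatic for Hamiltonian flows if $\kappa\neq0$, since the symplectic area of a disc is then a fixed multiple of its Maslov index \cite{Cie-Gol}. In particular, Theorem \ref{theo-main} covers all monotone Lagrangians in $\mathbb{CP}^n$. If $\kappa\leq0$, we also treat singularities at infinite time, see Theorem \ref{theo-blow-up}.

Note that Theorem \ref{theo-main} asserts the existence of a soliton among the blow-up limits at $x$. We do not claim that all blow-up limits are solitons, and we do not know whether rationality can be dropped in general.

Theorem \ref{theo-main} is a consequence of the following result on ancient solutions. The terminology is explained in Section \ref{sec-ancient}.

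\begin{theo}[Solitons in the past of an ancient solution]\label{theo-ancient}
Consider a non-flat ancient Lagrangian mean curvature flow in $\CC^n$ which is properly immersed, exact and zero-Maslov. Assume that its second fundamental form, its Lagrangian angle and its area ratios are uniformly bounded. Then it has a rescaled limit as $t\to-\infty$ which is a non-flat special Lagrangian or a non-flat translator.
\end{theo}

Our use of a frequency function follows the work of Deruelle-Schulze \cite{Der-Sch} on expanding Ricci solitons, which builds on Bernstein \cite{Ber} and Garofalo-Lin \cite{Gar-Lin}. They start from a weak rate of convergence at infinity and improve it to the optimal one by bounding a frequency function through a Rellich-Ne\v{c}as identity. They then obtain a trace at infinity, on which the geometry imposes algebraic constraints. Our argument has similar steps at $t=-\infty$ for the function
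$$B=\beta+2t\theta,$$
where $\beta$ is a primitive of the Liouville form. This function was introduced by Neves \cite{Nev-Zer}. It solves the heat equation and its gradient measures the failure of the flow to be a self-shrinker.

In \cite{Der-Sch}, the gauge has to be estimated together with the frequency. A similar coupling appears here, since there is no asymptotic model to start with: the size of the region on which the flow is almost flat depends on the growth of $B$, and this growth depends in turn on the size of the region. We show that, unless a soliton has already appeared, $B$ grows at most linearly. Its trace at infinity then consists of finitely many affine functions on affine Lagrangian planes, and the slope of each function is dictated by the position of its plane. This constraint yields equation \eqref{eq:soliton} in the limit along the curved part of the flow, or else splits off a line.

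Parabolic frequency functions go back to Poon \cite{Poo}, and were studied along mean curvature flow in \cite{Bal-Ho-Lee}. Colding-Minicozzi \cite{Col-Min} used caloric functions of polynomial growth to obtain rigidity of ancient flows. The idea of detecting a Lagrangian translator through a linear relation between caloric functions is due to Lotay-Schulze-Sz\'ekelyhidi \cite{LSS-Anc}, who also make use of $B$. Their relation is found by counting caloric functions on two planes. Ours comes from the constraint above, so that the number of planes, their multiplicities and their intersections play no role.

\subsection{Outline of paper}
Section \ref{sec-setup} fixes the class of ancient solutions, collects the identities satisfied by $B$ and introduces the frequency function. In Section \ref{sec-growth}, we show that $B$ grows subquadratically on every solution in this class: this is Theorem \ref{theo-subquad}.

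Section \ref{sec-curv} deals with the region where $B$ is small compared to $|t|$. By Lemma \ref{lemma-wild}, large curvature in this region produces a soliton. In the opposite case, Proposition \ref{prop-gauss} gives a Gaussian bound on the curvature there. This bound is the input for Section \ref{sec-freq}, where the frequency function is estimated in Proposition \ref{prop-freq} and the linear growth of $B$ is deduced in Theorem \ref{theo-linear}.

The trace at infinity is constructed in Section \ref{sec-trace}, and its constraint is exploited in Proposition \ref{prop-constraint}. Theorems \ref{theo-ancient} and \ref{theo-main} are proved in Section \ref{sec-models}.

\section{Setup}\label{sec-setup}

\subsection{Ancient solutions and their backward limits}\label{sec-ancient}

On $\CC^n$ we have $\omega=\langle J\cdot,\cdot\rangle$. The Liouville form is $\lambda:=\langle J\bx,\cdot\rangle$, where $\bx$ is the position vector, so that $d\lambda=2\omega$. Given a flow $F$, we regard $\bx=F$ and $t$ as functions on spacetime. We write $L_t$ for $L$ with the metric induced at time $t$, and $\Box:=\partial_t-\Delta$. Integrals over $L_t$ are taken with respect to the induced measure $\mu_t$.

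\begin{defn}\label{def-adm}
A mean curvature flow $F:L\times(-\infty,0]\to\CC^n$ of proper Lagrangian immersions of a connected manifold is \emph{admissible} if the following holds for some $\Lambda>0$.
\begin{enumerate}
\item $|A|\leq\Lambda$, and $\mu_t(\{|\bx-x_0|\leq r\})\leq\Lambda r^n$ for all $x_0\in\CC^n$, $r>0$ and $t\leq0$.
\item There is a function $\theta$ with $\bH=J\nabla\theta$, $\Box\theta=0$ and $|\theta|\leq\Lambda$.
\item The pullback of $\lambda$ to $L_t$ is exact for all $t\leq0$.
\end{enumerate}
\end{defn}

These are the flows considered in Theorem \ref{theo-ancient}. Until the end of Section \ref{sec-trace}, $F$ denotes an admissible flow, and $C$ and $c$ denote positive constants which may depend on $F$ and may change between occurrences.

For a spacetime point $q$ and $r>0$, let
$$\calU(q,r):=\{|\bx-\bx(q)|\leq r,\ \ t(q)-r^2\leq t\leq t(q)\}\subset L\times(-\infty,0].$$
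In any codimension, the second fundamental form solves a parabolic system of the form $\Box A=A\ast A\ast A$, see \cite{Smo-Sur}. In particular,
\begin{equation}\label{eq:evo-A}
\Box|A|\leq C_n|A|^3\qquad\text{where $A\neq0$}.
\end{equation}
We will use the standard interior estimates in the following form. If $|A|\leq C_0r^{-1}$ on $\calU(q,r)$ and $\Box u=0$, then for $k\geq1$,
\begin{equation}\label{eq:interior}
r|\nabla u|(q)\leq C(n,C_0)\sup_{\calU(q,r)}|u|,\qquad r^k|\nabla^kA|(q)\leq C(n,k,C_0)\sup_{\calU(q,r)}|A|.
\end{equation}

Let $q_i=(p_i,t_i)$ be a sequence with $t_i\to-\infty$ and $Q_i:=|A|(q_i)>0$. Suppose that the flows
$$(p,t)\mapsto Q_i\left(F(p,t_i+Q_i^{-2}t)-F(p_i,t_i)\right),\qquad t\leq0,$$
based at $p_i$, converge in the smooth pointed sense to a complete connected flow with bounded second fundamental form. We call this flow a \textit{backward limit} of $F$. It is non-flat, since $|A|=1$ at its base point. It is also admissible: conditions (1)--(3) pass to the limit, and a complete immersion with bounded second fundamental form and locally finite area is proper. By a diagonal argument, a backward limit of a backward limit of $F$ is a backward limit of $F$.

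Backward limits will be produced by the usual point selection.

\begin{lemma}\label{lemma-select}
Let $K>0$ and let $q$ be a point with $Q:=|A|(q)>0$. Then there is $q'\in\calU(q,2K/Q)$ such that
$$Q':=|A|(q')\geq Q\qquad\text{and}\qquad|A|\leq2Q'\ \text{ on }\ \calU(q',K/Q').$$
\end{lemma}

\begin{proof}
If $q$ does not have the required property, replace it by a point of $\calU(q,K/Q)$ at which $|A|>2Q$, and repeat. The process stops because $A$ is bounded. The displacements in space and time are bounded by geometric series whose sums are at most $2K/Q$ and $4K^2/Q^2$.
\end{proof}

If Lemma \ref{lemma-select} is applied to points $q_i$ with $t(q_i)\to-\infty$ and to constants $K_i\to+\infty$, then by \eqref{eq:interior} a subsequence of $(q_i')$ generates a backward limit.

\subsection{Identities along the flow}

The next lemma is due to Neves \cite{Nev-Zer}. We include the short computation to fix the signs.

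\begin{lemma}\label{lemma-B}
There is a family of primitives $\beta$ of $\lambda$ on $L_t$ such that
\begin{equation}\label{eq:beta}
\nabla\beta=J\bx^{\perp},\qquad\Box\beta=-2\theta.
\end{equation}
The function $B:=\beta+2t\theta$ satisfies
\begin{equation}\label{eq:B}
\Box B=0,\qquad\nabla B=J\left(\bx^{\perp}-2t\bH\right),\qquad|\nabla^2B|\leq C\left(|\bx||A|+|t||\nabla A|\right).
\end{equation}
\end{lemma}

\begin{proof}
Since $J$ exchanges tangent and normal spaces, any primitive has gradient $(J\bx)^{\top}=J\bx^{\perp}$ and Hessian $\langle J\bx,A\rangle$. Hence $\Delta\beta=\langle J\bx,\bH\rangle$. By Cartan's formula,
$$d(\partial_t\beta)=d\langle J\bx,\bH\rangle+2\omega(\bH,\cdot)=d(\Delta\beta-2\theta).$$
As $L$ is connected, we obtain \eqref{eq:beta} after adding a function of time to $\beta$. Then \eqref{eq:B} follows from $\Box\theta=0$ and $\nabla\theta=-J\bH$.
\end{proof}

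\subsection{Gaussian integrals and the frequency function}

For a spacetime point $q$, we set
$$\Phi_q:=\big(4\pi(t(q)-t)\big)^{-\frac n2}e^{-\frac{|\bx-\bx(q)|^2}{4(t(q)-t)}},\qquad\Phi:=(4\pi|t|)^{-\frac n2}e^{-\frac{|\bx|^2}{4|t|}}.$$
Let $u$ be a smooth function which grows at most polynomially in $\bx$, together with $\nabla u$, $\nabla^2u$ and $\partial_tu$. In view of \eqref{eq:B}, Huisken's monotonicity formula \cite{Hui}, in its weighted form \cite{Eck}, reads
\begin{equation}\label{eq:huisken}
\frac{d}{dt}\int_{L_t}u\,\Phi=\int_{L_t}\left(\Box u-u\frac{|\nabla B|^2}{4t^2}\right)\Phi.
\end{equation}
If $u\geq0$, the same formula centered at $q$ gives, for $s<t(q)$,
\begin{equation}\label{eq:mean-value}
u(q)\leq\int_{L_s}u\,\Phi_q+\int_s^{t(q)}\!\!\int_{L_t}(\Box u)\,\Phi_q\,dt.
\end{equation}
In particular, if $\Box u=0$ and $u$ has any sign, then $|u|(q)\leq\int_{L_s}|u|\,\Phi_q$, as one sees by considering $\sqrt{u^2+\delta}$ and letting $\delta\to0$. The choice $u=1+\theta^2$ in \eqref{eq:huisken} yields
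\begin{equation}\label{eq:energy}
\int_{-\infty}^{0}\int_{L_t}\left(|\bH|^2+\frac{|\nabla B|^2}{4t^2}\right)\Phi\,dt<+\infty.
\end{equation}

We will use the notation
$$y:=\frac{\bx}{\sqrt{|t|}},\qquad\br:=\sqrt{|\bx|^2+|t|},\qquad\calP_r:=\{|\bx|\leq r,\ -r^2\leq t\leq0\}.$$
If $q\in\calP_r$, then $\Phi_q\leq Ce^{|y|}\Phi$ at time $-2r^2$. The Cauchy-Schwarz inequality and the bound on the area ratios therefore give
\begin{equation}\label{eq:recenter}
\int_{L_{-2r^2}}|u|\,\Phi_q\leq C\bigg(\int_{L_{-2r^2}}u^2\,\Phi\bigg)^{\frac12},\qquad q\in\calP_r.
\end{equation}
Finally, we measure the growth of $B$ by the two functions
$$m(r):=\sup_{\calP_r}|B|,\qquad I(r):=\int_{L_{-r^2}}B^2\,\Phi,$$
and we define the \textit{frequency function}
$$N(r):=\frac{rI'(r)}{2I(r)}.$$
Linear growth corresponds to $N=1$. The next section shows that $I$ is finite, and that it is positive for large $r$ unless $B\equiv0$.

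\section{Integral growth estimates}\label{sec-growth}

The gradient bound contained in \eqref{eq:B} does not control the growth of $B$, because points which are close in $\CC^n$ can be arbitrarily far apart in $L_t$. We use \eqref{eq:energy} instead.

\begin{theo}\label{theo-subquad}
Every admissible flow satisfies $m(r)=o(r^2)$ as $r\to+\infty$. Moreover, for all $r>0$,
\begin{equation}\label{eq:m-I}
m(r)^2\leq C\,I(\sqrt2\,r)<+\infty.
\end{equation}
\end{theo}

\begin{proof}
Let $f(b):=b^2/(1+b^2)$. Then $0\leq f\leq1$, $|f'|\leq1$, $|f''|\leq2$ and $f(a+b)\leq2f(a)+2f(b)$.

\begin{claim}\label{claim-measure}
We have $\displaystyle\lim_{s\to-\infty}\int_{L_s}f(B/s)\,\Phi=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-measure}]
Fix $s<t_0<0$. For $t\in[s,t_0]$, the function $u:=f(B/s)$ satisfies $|\Box u|\leq2|\nabla B|^2/t^2$. Hence \eqref{eq:huisken} gives
$$\int_{L_s}f(B/s)\,\Phi\leq\int_{L_{t_0}}f(B/s)\,\Phi+9\int_{-\infty}^{t_0}\int_{L_t}\frac{|\nabla B|^2}{4t^2}\,\Phi\,dt.$$
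For fixed $t_0$, the first term on the right tends to $0$ as $s\to-\infty$ by dominated convergence. The second term tends to $0$ as $t_0\to-\infty$ by \eqref{eq:energy}.
\end{proof}

\begin{claim}\label{claim-quad}
We have $m(r)\leq Cr^2$ for $r\geq1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-quad}]
Let $K\geq2$, $s:=-2r^2$ and $u:=f\big(\beta/(Kr^2)\big)$. By \eqref{eq:beta},
$$|\Box u|\leq\frac{2\Lambda}{Kr^2}+\frac{2|\bx|^2}{K^2r^4}.$$
For $q\in\calP_r$, the last term in \eqref{eq:mean-value} is thus at most $C/K$. At time $s$ we have $\beta=B+4r^2\theta$, so that $u^2\leq u\leq2f(B/s)+CK^{-2}$. It follows from \eqref{eq:mean-value} and \eqref{eq:recenter} that
$$\sup_{\calP_r}u\leq C\left(\int_{L_s}f(B/s)\,\Phi\right)^{\frac12}+\frac CK,$$
with $C$ independent of $K$ and $r$. By Claim \ref{claim-measure}, we can fix $K$ such that the right-hand side is at most $\frac12$ for all large $r$. This means that $|\beta|\leq Kr^2$ on $\calP_r$, and hence $m(r)\leq(K+2\Lambda)r^2$. Since $m$ is non-decreasing, the claim follows.
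\end{proof}

By Claim \ref{claim-quad}, $|B|\leq C(1+\br^2)$. So $I$ is finite and the mean value inequality applies to $|B|$. Together with \eqref{eq:recenter}, this proves \eqref{eq:m-I}. At time $-r^2$, $r\geq1$, the function $b:=B/r^2$ satisfies
$$b^2=f(b)^{\frac12}\,|b|\,(1+b^2)^{\frac12}\leq Cf(b)^{\frac12}(1+|y|^4).$$
The Cauchy-Schwarz inequality and Claim \ref{claim-measure} now give $I(r)=o(r^4)$. By \eqref{eq:m-I}, $m(r)=o(r^2)$.
\end{proof}

\section{Preliminary curvature bounds}\label{sec-curv}

Where $B$ is small compared to $|t|$, identity \eqref{eq:B} says that $\bH$ is close to $\bx^{\perp}/2t$. On scales much smaller than $\sqrt{|t|}$, the vector $\bx/2t$ is essentially constant, and one recognizes the soliton equation. The following definition excludes the situation in which this already produces a soliton.

\begin{defn}\label{def-tame}
An admissible flow is \emph{tame} if there is no sequence of points $q_i$ such that $t_i:=t(q_i)\to-\infty$ and, with $Q_i:=|A|(q_i)$ and $\br_i:=\br(q_i)$,
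\begin{equation}\label{eq:wild}
\frac{m(2\br_i)}{|t_i|}\to0,\qquad Q_i^2|t_i|\to+\infty,\qquad\sup_i\frac{\br_i}{Q_i|t_i|}<+\infty.
\end{equation}
\end{defn}

\begin{lemma}\label{lemma-wild}
If $F$ is not tame, then one of its backward limits is a soliton.
\end{lemma}

\begin{proof}
Let $(q_i)$ satisfy \eqref{eq:wild}, and choose $K_i\to+\infty$ with $K_i/Q_i=o(\sqrt{|t_i|})$. Let $q_i'$ and $Q_i'\geq Q_i$ be given by Lemma \ref{lemma-select}. We may assume that $(q'_i)$ generates a backward limit. On $\calU(q_i',K_i/Q_i')$ we have
\begin{equation}\label{eq:wild-pos}
t=(1+o(1))t_i,\qquad|\bx-\bx(q_i)|=o(\sqrt{|t_i|})=o(Q_i'|t_i|).
\end{equation}
In particular, this set lies in $\calP_{2\br_i}$ for large $i$. We apply \eqref{eq:interior} to $B$ at the scale $1/Q_i'$ and obtain, on $\calU(q_i',K_i/(2Q_i'))$,
$$|\bx^{\perp}-2t\bH|=|\nabla B|\leq CQ_i'\,m(2\br_i)=o(Q_i'|t_i|).$$
Dividing by $2Q_i'|t_i|$ and using \eqref{eq:wild-pos}, we find that
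$$\left|\frac{\bH}{Q_i'}-v_i^{\perp}\right|\to0\qquad\text{on this set, where }v_i:=\frac{\bx(q_i)}{2t_iQ_i'}.$$
The vectors $v_i$ are bounded by \eqref{eq:wild}, so a subsequence converges to some $v\in\CC^n$. Since $\bH/Q_i'$ is the mean curvature vector of the rescaled flow, the limit satisfies $\bH=v^{\perp}$.
\end{proof}

\begin{lemma}\label{lemma-small}
Let $F$ be tame and let $\delta>0$. Then there are $\eps_0>0$ and $r_0>0$ such that
$$|A|\leq\delta\frac{\br}{|t|}\qquad\text{at all points with }t\leq-r_0^2\text{ and }m(2\br)\leq\eps_0|t|.$$
\end{lemma}

\begin{proof}
We first note that, for each $K>0$,
\begin{equation}\label{eq:type-one}
\sup_{\{|y|\leq K\}}|A|^2|t|<+\infty.
\end{equation}
Indeed, a sequence in $\{|y|\leq K\}$ along which $|A|^2|t|\to+\infty$ would have $t_i\to-\infty$ because $A$ is bounded, and it would satisfy \eqref{eq:wild} by Theorem \ref{theo-subquad}.

Suppose that the lemma fails. Then there are points $q_i=(p_i,t_i)$ with $t_i\to-\infty$, $m(2\br_i)=o(|t_i|)$ and $Q_i>\delta\br_i/|t_i|$. Since $F$ is tame, $Q_i^2|t_i|$ is bounded, and therefore $\br_i\leq C\sqrt{|t_i|}$. Consider the flows $|t_i|^{-1/2}F(\cdot,|t_i|t)$, based at $(p_i,-1)$. By \eqref{eq:type-one} and \eqref{eq:interior}, their curvatures and all their derivatives are uniformly bounded over compact subsets of $\CC^n\times(-\infty,0)$. A subsequence of the slices at time $-1$ thus converges smoothly to a complete connected immersion $\Sigma$, and $|A|\geq\delta$ at the base point. By \eqref{eq:energy}, both $\bH$ and $\bx^{\perp}+2\bH$ vanish on $\Sigma$.

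So the position vector is tangent to $\Sigma$. Differentiating this property gives $A(\bx,\cdot)=0$, which means that the tangent plane is constant along the flow lines of $-\bx$. Each of these has finite length and converges to a point of the discrete set $\{\bx=0\}\subset\Sigma$. The Gauss map of $\Sigma$ therefore takes only countably many values, and so it is constant. This contradicts $|A|\geq\delta$.
\end{proof}

The maximum principle turns this into a much stronger bound.

\begin{prop}\label{prop-gauss}
Let $F$ be tame. There are positive constants $\eps_0$, $r_0$, $c$ and $C$ with the following property. Let $r\geq r_0$ and $R\geq1$ be such that
\begin{equation}\label{eq:gauss-hyp}
m(10Rs)\leq\eps_0s^2\qquad\text{for all $s\geq r$}.
\end{equation}
Then
\begin{align}
\sqrt{|t|}\,|A|&\leq Ce^{-cR^2}\qquad\text{on }\{t\leq-r^2,\ |y|\leq3R\},\label{eq:gauss-A}\\
|t|\,|\nabla A|&\leq Ce^{-cR^2}\qquad\text{on }\{t\leq-r^2,\ |y|\leq2R\}.\label{eq:gauss-DA}
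\end{align}
\end{prop}

\begin{proof}
Fix $\delta\in(0,1)$ with $C_n\delta^2\leq\frac1{16n}$, where $C_n$ is the constant in \eqref{eq:evo-A}, and take $\eps_0$ and $r_0$ from Lemma \ref{lemma-small}. On the region $\mathcal D:=\{t\leq-r^2,\ |y|\leq4R\}$ we have $2\br\leq10R\sqrt{|t|}$. By \eqref{eq:gauss-hyp} and Lemma \ref{lemma-small}, the function $w:=\sqrt{|t|}\,|A|$ satisfies $w^2\leq\delta^2(1+|y|^2)$ on $\mathcal D$. Hence, where $w>0$,
$$|t|\Box w\leq\left(-\frac12+\frac{1+|y|^2}{16n}\right)w.$$
Since $\Box|\bx|^2=-2n$, the function $\phi:=e^{|y|^2/8n}$ satisfies
$$|t|\Box\phi=\left(\frac{|y|^2-2n}{8n}-\frac{|y^{\top}|^2}{16n^2}\right)\phi\geq\left(-\frac14+\frac{|y|^2}{16n}\right)\phi.$$
The quotient $\zeta:=w/\phi$ is therefore bounded on $\mathcal D$ and, where it is positive,
$$\Box\zeta-2\langle\nabla\log\phi,\nabla\zeta\rangle\leq-\frac{\zeta}{8|t|}.$$
On the lateral boundary $\{|y|=4R\}$ we have $\zeta\leq5Re^{-2R^2/n}$. The part of $\mathcal D$ after any time $t_0$ is compact, so the maximum principle gives
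$$\zeta\leq5Re^{-2R^2/n}+C(t/t_0)^{\frac18}\qquad\text{on }\mathcal D\cap\{t\geq t_0\}.$$
Letting $t_0\to-\infty$, we get $w\leq5Re^{-7R^2/8n}$ for $|y|\leq3R$. This proves \eqref{eq:gauss-A}, and \eqref{eq:gauss-DA} follows from \eqref{eq:interior} at the scale $\sqrt{|t|}$.
\end{proof}

\section{Frequency bounds}\label{sec-freq}

In this section $F$ is tame. The goal is to show that $B$ grows at most linearly, so we may assume $B\not\equiv0$. Define
$$\eps(r):=\sup_{s\geq r}\frac{m(s)}{s^2},\qquad R(r):=\eps(r)^{-\frac14}.$$
The function $\eps$ is positive and non-increasing, and it tends to $0$ by Theorem \ref{theo-subquad}. We have no information on the rate at this stage.

If $R(r)\geq1$, then $m(10R(r)s)\leq100\,\eps(r)^{1/2}s^2$ for $s\geq r$. We can thus fix $r_1\geq1$ such that, for all $r\geq r_1$, Proposition \ref{prop-gauss} applies with $R=R(r)$ and $I(r)>0$. At time $t=-r^2$, $r\geq r_1$, we then have
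\begin{align}
|B|&\leq\eps(r)\,r^2(1+|y|^2)&&\text{everywhere},\label{eq:B-0}\\
|\nabla B|&\leq C\eps(r)\,r(1+|y|^2)&&\text{if }|y|\leq2R(r),\label{eq:B-1}\\
r|A|+|\nabla^2B|&\leq Ce^{-cR(r)^2}&&\text{if }|y|\leq2R(r).\label{eq:B-2}
\end{align}
Here \eqref{eq:B-0} comes from the definition of $\eps$, and \eqref{eq:B-1} from \eqref{eq:gauss-A} and \eqref{eq:interior} at the scale $r$. Estimate \eqref{eq:B-2} comes from \eqref{eq:B} and Proposition \ref{prop-gauss}.

We start with a Rellich-Ne\v{c}as identity on the region where the flow is almost flat.

\begin{lemma}\label{lemma-rellich}
For $r\geq r_1$,
$$2r^2\int_{L_{-r^2}\cap\{|y|\leq R(r)\}}|\nabla B|^2\,\Phi\leq I(r)+Cr^4e^{-cR(r)^2}.$$
\end{lemma}

\begin{proof}
We work at time $-r^2$ and write $R=R(r)$. Let $u:=\langle\bx,\nabla B\rangle$. Since $\nabla\Phi=-\Phi\,\bx^{\top}/2r^2$,
\begin{equation}\label{eq:rellich}
\Phi^{-1}\Div\big((2B-u)\,\Phi\,\nabla B\big)=|\nabla B|^2-\frac{B^2}{2r^2}+\frac{(B-u)^2}{2r^2}+E,
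\end{equation}
where
$$E:=\langle\nabla(B-u),\nabla B\rangle+(2B-u)\Delta B.$$
For a tangent vector $V$, we have
$$\nabla_V(u-B)=\langle\bx,A(V,\nabla B)\rangle+\nabla^2B(\bx^{\top},V).$$
Every term of $E$ thus contains a factor $A$ or $\nabla^2B$. By \eqref{eq:B-0}--\eqref{eq:B-2}, $|E|\leq Cr^2e^{-cR^2}$ on $\{|y|\leq2R\}$.

Let $0\leq\chi\leq1$ be a cut-off function which equals $1$ on $\{|y|\leq R\}$, is supported in $\{|y|\leq2R\}$ and satisfies $|\nabla\chi|\leq C/r$. We multiply \eqref{eq:rellich} by $\chi\Phi$, integrate, and discard the term $(B-u)^2$. This gives
$$\int_{L_{-r^2}}\chi|\nabla B|^2\,\Phi\leq\frac{I(r)}{2r^2}+Cr^2e^{-cR^2}+\int_{L_{-r^2}}|\nabla\chi|\,|2B-u|\,|\nabla B|\,\Phi.$$
The last integrand is supported in $\{R\leq|y|\leq2R\}$. By \eqref{eq:B-0}, \eqref{eq:B-1} and the decay of $\Phi$, its integral is at most $Cr^2e^{-cR^2}$.
\end{proof}

On the complementary region there is no scale-invariant bound on the curvature. We control its contribution
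$$\calT(r):=\frac1{r^2}\int_{L_{-r^2}\cap\{|y|\geq R(r)\}}(1+|y|^4)|\nabla B|^2\,\Phi$$
only after averaging in time.

\begin{lemma}\label{lemma-tail}
For $r\geq r_1$, we have $\displaystyle\frac1r\int_r^{2r}\calT(s)\,ds\leq Ce^{-cR(r)^2}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth compactly supported function on $\CC^n$, with Euclidean gradient $D\varphi$. Since $\Box B=0$, an integration by parts and Young's inequality give
\begin{align*}
\frac d{dt}\int_{L_t}\varphi^2B^2&=\int_{L_t}-2\varphi^2|\nabla B|^2-4\varphi B\langle D\varphi,\nabla B\rangle+B^2\left(2\varphi\langle D\varphi,\bH\rangle-\varphi^2|\bH|^2\right)\\
&\leq\int_{L_t}-\varphi^2|\nabla B|^2+5B^2|D\varphi|^2.
\end{align*}
Take for $\varphi$ a standard cut-off function for the ball of radius $r$ about a point $x_0\in\CC^n$. Since $|B|\leq C(1+\br^2)$ and the area ratios are bounded, we obtain
$$\int_{-4r^2}^{-r^2}\int_{L_t\cap\{|\bx-x_0|\leq r\}}|\nabla B|^2\,dt\leq Cr^{n+4}\left(1+\frac{|x_0|}r\right)^4.$$
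For $s\in[r,2r]$, the domain of integration in $\calT(s)$ is contained in $\{|\bx|\geq R(r)r\}$, and $\Phi\leq Cr^{-n}e^{-|\bx|^2/16r^2}$ there. We cover this region by balls of radius $r$ centered on a lattice of mesh comparable to $r$. Summing the estimates over these balls proves the lemma.
\end{proof}

\begin{prop}\label{prop-freq}
For $r\geq r_1$, the frequency function satisfies
\begin{equation}\label{eq:freq}
N(r)\leq1+\frac{Cr^4}{I(r)}\left(\eps(r)^4+\calT(r)\right).
\end{equation}
In particular, if $r_1\leq r\leq s\leq2r$, then
\begin{equation}\label{eq:doubling}
\frac{I(s)}{s^2}\leq\frac{I(r)}{r^2}+Cr^2\eps(r)^4.
\end{equation}
\end{prop}

\begin{proof}
Formula \eqref{eq:huisken} with $u=B^2$ gives
$$rI'(r)=4r^2\int_{L_{-r^2}}|\nabla B|^2\,\Phi+\frac1{2r^2}\int_{L_{-r^2}}B^2|\nabla B|^2\,\Phi.$$
By \eqref{eq:B-0}, the region $\{|y|\geq R(r)\}$ contributes at most $Cr^4\calT(r)$ to the right-hand side. On $\{|y|\leq R(r)\}$, the first term is estimated by Lemma \ref{lemma-rellich}, and the second is at most $Cr^4\eps(r)^4$ by \eqref{eq:B-0} and \eqref{eq:B-1}. Since $e^{-cR(r)^2}\leq C\eps(r)^4$, we arrive at
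$$rI'(r)\leq2I(r)+Cr^4\left(\eps(r)^4+\calT(r)\right),$$
which is \eqref{eq:freq}. Equivalently, $(I/r^2)'\leq Cr(\eps^4+\calT)$. Integrating this inequality and using Lemma \ref{lemma-tail} gives \eqref{eq:doubling}.
\end{proof}

The error in \eqref{eq:doubling} is expressed through $\eps$, which is in turn controlled by $I$. We now close this loop.

\begin{theo}\label{theo-linear}
If $F$ is tame, then $m(r)\leq Cr$ for all $r\geq1$.
\end{theo}

\begin{proof}
Let $\bar\eps(s):=\eps(\max\{s,r_1\})$ and
$$G(r):=\int_0^rs\,\bar\eps(s)^4\,ds.$$
Then $G$ is increasing and $G(r_1)>0$. Moreover, $G(r)/r^2=\int_0^1\sigma\,\bar\eps(\sigma r)^4\,d\sigma$ is non-increasing and tends to $0$. As $\bar\eps$ is non-increasing, we also have $s^2\bar\eps(s)^4\leq C(G(s)-G(s/2))$. Summing \eqref{eq:doubling} over the radii $2^kr_1\leq r$ therefore gives
$$I(r)\leq Cr^2G(r),\qquad r\geq r_1.$$
By \eqref{eq:m-I} and the monotonicity of $G/r^2$, it follows that for $r\geq r_1$,
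\begin{equation}\label{eq:m-G}
m(r)^2\leq Cr^2G(r),\qquad\eps(r)^2\leq C\sup_{s\geq r}\frac{G(s)}{s^2}=C\frac{G(r)}{r^2}.
\end{equation}
Consequently $G'=r\eps^4\leq CG^2/r^3$ almost everywhere on $[r_1,+\infty)$, that is,
$$-\left(\frac1G\right)'(r)\leq\frac C{r^3}.$$
If $G$ were unbounded, integration from $r$ to $+\infty$ would give $G(r)\geq r^2/C$, which contradicts $G(r)=o(r^2)$. So $G$ is bounded, and the theorem follows from \eqref{eq:m-G}.
\end{proof}

\begin{rk}
The linear rate is optimal. On the grim reaper, the function $B$ grows linearly along each asymptote which does not pass through the origin, since $|\nabla B|$ tends to the distance from that asymptote to the origin.
\end{rk}

\section{Decay estimates and traces at infinity}\label{sec-trace}

\subsection{Existence of the trace}

With linear growth available, Proposition \ref{prop-gauss} reaches distances of order $|t|$ rather than $\sqrt{|t|}$. Denote by $\Pi$ the tangent plane, viewed as a map from spacetime to the Lagrangian Grassmannian of $\CC^n$, and consider
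$$Z:=\big(\Pi,\ \bx^{\perp},\ B-\langle J\bx^{\perp},\bx\rangle\big).$$

\begin{theo}\label{theo-trace}
Let $F$ be tame. There are $c_1>0$ and $r_2>0$ such that the following holds on $\calC:=\{t\leq-r_2^2,\ |\bx|\leq c_1|t|\}$.
\begin{enumerate}
\item $|A|+|\nabla A|\leq Ce^{-c|t|}$.
\item If $(p,t)\in\calC$, then the trace at infinity $\tr_{\infty}(p):=\lim_{s\to-\infty}Z(p,s)$ exists. It takes only finitely many values $(P_a,z_a,b_a)$, $1\leq a\leq k$.
\item If $(p,t)\in\calC$ and $\tr_{\infty}(p)=(P_a,z_a,b_a)$, then at $(p,t)$,
\begin{equation}\label{eq:trace}
\dist(\Pi,P_a)+|\bx^{\perp}-z_a|+\big|B-b_a-\langle Jz_a,\bx\rangle\big|\leq Ce^{-c|t|}.
\end{equation}
\item The vectors $z_1,\dots,z_k$ all vanish if and only if $F$ is a static plane through the origin.
\end{enumerate}
\end{theo}

\begin{proof}
By Theorem \ref{theo-linear}, condition \eqref{eq:gauss-hyp} holds with $R=c_1r$ if $c_1$ is small and $r$ is large. Proposition \ref{prop-gauss} at time $-r^2$ gives (1).

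Increase $r_2$ so that $|\bH|<c_1$ on $\calC$. If $(p,t)\in\calC$, then $(p,s)\in\calC$ for all $s\leq t$, and $\bx(p,s)$ converges as $s\to-\infty$. We have $|\nabla\Pi|\leq C|A|$, $|\partial_t\Pi|\leq C|\nabla A|$ and $\partial_t\bx=\bH$. Hence
$$|\nabla(\bx^{\perp})|\leq C|\bx||A|,\qquad|\partial_t(\bx^{\perp})|\leq C\left(|A|+|\bx||\nabla A|\right),$$
where $\bx^{\perp}$ is differentiated as a map to $\CC^n$. Moreover, $\partial_tB=\Delta B$ and $\nabla B-J\bx^{\perp}=-2tJ\bH$ by \eqref{eq:B}. It follows that on $\calC$,
$$|\nabla Z|+|\partial_tZ|\leq C(1+\br^2)\left(|A|+|\nabla A|\right)\leq Ce^{-c|t|}.$$
The bound on $\partial_tZ$ shows that $\tr_{\infty}(p)$ exists and that \eqref{eq:trace} holds.

Suppose that $p_1,\dots,p_k$ have pairwise different traces, and fix $\rho>0$. By the bound on $\nabla Z$, the intrinsic balls of radius $\rho$ about these points in $L_t$ are disjoint for $t$ sufficiently negative. Their volumes tend to $\omega_n\rho^n$ as $t\to-\infty$, where $\omega_n$ is the volume of the unit ball in $\RR^n$. They lie in $\{|\bx|\leq\rho+C'\}$, where $C'$ depends only on the points $p_a$. Letting $\rho\to+\infty$, we get $k\omega_n\leq\Lambda$. This proves (2) and (3).

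If all the $z_a$ vanish, then $B$ is bounded on $\calC$ by \eqref{eq:trace}. Since $|B|\leq C(1+\br)$ everywhere, $I$ is bounded, and so is $m$ by \eqref{eq:m-I}. For large $r$, condition \eqref{eq:gauss-hyp} then holds for every $R$, and thus $A\equiv0$ for $t\leq-r^2$. By \eqref{eq:evo-A} and the maximum principle, $A\equiv0$ at all times. So $F$ is a static plane, on which $\bx^{\perp}=0$. The converse is clear.
\end{proof}

\subsection{The constraint on the trace}

According to \eqref{eq:trace}, the slope of $B$ along the asymptotic plane $z_a+P_a$ is $Jz_a$. Because $J$ is skew-symmetric, this allows us to cancel the leading term of $B$ in a given direction by a single linear function on $\CC^n$, simultaneously on all the planes which contain that direction. The heat equation then carries this cancellation out of $\calC$, into the region where the flow is curved.

\begin{prop}\label{prop-constraint}
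Let $F$ be tame, let $e\in\CC^n$ be a unit vector and let $\rho_i\to+\infty$. Define
$$\Psi_i:=B+\rho_i\langle Je,\bx\rangle.$$
If $(q_i)$ is a sequence of points with $\bx(q_i)/\rho_i\to e$ and $|t(q_i)|=O(\rho_i)$, then $\Psi_i(q_i)=o(\rho_i)$.
\end{prop}

\begin{proof}
Since there are finitely many planes $P_a$, we can choose $\eta\in(0,1)$ such that $\dist(e,P_a)\geq2\eta$ whenever $e\notin P_a$. Let $s_i:=-K\rho_i$, where $K\geq2/c_1$ is fixed so large that $t(q_i)-s_i\geq\rho_i$. For large $i$, the set
$$W_i:=L_{s_i}\cap\{|\bx-\rho_ie|\leq\eta\rho_i\}$$
is contained in $\calC$.

Consider a point of $W_i$ with trace $(P_a,z_a,b_a)$. By \eqref{eq:trace}, its position $\bx$ lies within distance $Ce^{-c\rho_i}$ of $z_a+P_a$. Therefore $\dist(e,P_a)\leq\eta+C/\rho_i$, which forces $e\in P_a$ if $i$ is large. As $P_a$ is Lagrangian, $Je$ is orthogonal to $P_a$, and so $\langle Je,\bx\rangle=\langle Je,z_a\rangle+O(e^{-c\rho_i})$. Using \eqref{eq:trace} again, we obtain
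\begin{align*}
\Psi_i&=b_a+\langle Jz_a,\bx\rangle+\rho_i\langle Je,z_a\rangle+O(1)\\
&=b_a+\langle Jz_a,\bx-\rho_ie\rangle+O(1).
\end{align*}
Thus $|\Psi_i|\leq C(1+|\bx-\rho_ie|)$ on $W_i$. On the rest of $L_{s_i}$, Theorem \ref{theo-linear} gives $|\Psi_i|\leq C\rho_i(1+|\bx|)$, while $|\bx-\bx(q_i)|\geq\eta\rho_i/2$ for large $i$.

The coordinate functions solve the heat equation, so $\Box\Psi_i=0$. Since $\rho_i\leq t(q_i)-s_i\leq K\rho_i$, the mean value inequality and the bound on the area ratios yield
$$|\Psi_i|(q_i)\leq\int_{L_{s_i}}|\Psi_i|\,\Phi_{q_i}\leq C\left(|\bx(q_i)-\rho_ie|+\sqrt{\rho_i}\right)+Ce^{-c\rho_i}=o(\rho_i).\qedhere$$
\end{proof}

\section{Soliton models for singularities}\label{sec-models}

\subsection{Ancient solutions}

We now follow the curved part of a tame flow into the past.

\begin{prop}\label{prop-dichotomy}
Let $F$ be tame and non-flat. Then there are a backward limit of $F$, a unit vector $e\in\CC^n$ and a number $\sigma\geq0$ such that, on this limit,
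\begin{equation}\label{eq:limit}
e^{\perp}+\sigma\bH=0.
\end{equation}
\end{prop}

\begin{proof}
Let $S(t):=\sup_{L_t}|A|^2$ and choose $t_0$ with $S(t_0)>0$. By \eqref{eq:evo-A} and the maximum principle, $S(t)^{-1}\leq S(t_0)^{-1}+2C_n(t_0-t)$ for $t\leq t_0$. There is hence a sequence of points with $t\to-\infty$ along which $|A|^2|t|\geq c$. We apply Lemma \ref{lemma-select} to these points with constants $K_i\to+\infty$. This decreases neither $|A|$ nor $|t|$. We obtain points $q_i$ such that, with $t_i:=t(q_i)\to-\infty$ and $Q_i:=|A|(q_i)$,
\begin{equation}\label{eq:selected}
Q_i^2|t_i|\geq c,\qquad|A|\leq2Q_i\ \text{ on }\ \calU(q_i,K_i/Q_i).
\end{equation}

By Theorem \ref{theo-trace}(1), $q_i\notin\calC$ for large $i$. In other words, $\rho_i:=|\bx(q_i)|\geq c_1|t_i|$. Recall also that $Q_i\leq\Lambda$. After passing to a subsequence, we may therefore assume that $(q_i)$ generates a backward limit and that
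$$\frac{\bx(q_i)}{\rho_i}\to e,\qquad\frac{Q_i|t_i|}{\rho_i}\to\sigma\in[0,+\infty).$$

Fix $K\geq1$. By \eqref{eq:selected}, $Q_i^{-2}\leq C|t_i|\leq C\rho_i$. Hence, uniformly on $\calU(q_i,2K/Q_i)$,
\begin{equation}\label{eq:uniform}
\frac{\bx}{\rho_i}\to e,\qquad|t|=O(\rho_i),\qquad\frac{Q_i|t|}{\rho_i}=\frac{Q_i|t_i|}{\rho_i}+O\left(\frac1{Q_i\rho_i}\right)\to\sigma.
\end{equation}
Let $\Psi_i$ be as in Proposition \ref{prop-constraint}. We apply that proposition to points at which $|\Psi_i|$ attains its maximum over $\calU(q_i,2K/Q_i)$, and find that this maximum is $o(\rho_i)$. By \eqref{eq:interior} and \eqref{eq:selected}, it follows that $|\nabla\Psi_i|=o(Q_i\rho_i)=o(\rho_i)$ on $\calU(q_i,K/Q_i)$. On the other hand, \eqref{eq:B} gives
$$\frac{\nabla\Psi_i}{\rho_i}=J\left(\Big(\frac{\bx}{\rho_i}+e\Big)^{\perp}+2\,\frac{Q_i|t|}{\rho_i}\,\frac{\bH}{Q_i}\right).$$
Since $K$ is arbitrary, \eqref{eq:uniform} shows that the backward limit satisfies \eqref{eq:limit}.
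\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-ancient}]
We show by induction on $n$ that every non-flat admissible flow in $\CC^n$ has a soliton among its backward limits. If $F$ is not tame, this is Lemma \ref{lemma-wild}. If $F$ is tame, let $\hat F$, $e$ and $\sigma$ be given by Proposition \ref{prop-dichotomy}. When $\sigma>0$, the flow $\hat F$ is a translator with velocity $-e/\sigma$.

It remains to consider the case $\sigma=0$, in which $e$ is tangent to $\hat F$ everywhere. This cannot happen for $n=1$, since $\hat F$ is non-flat. Let $n\geq2$. The function $\langle Je,\bx\rangle$ solves the heat equation and has gradient $Je^{\perp}=0$, so it is constant. It vanishes at the base point, hence everywhere. The function $\langle e,\bx\rangle$ is independent of time, and its gradient is the parallel unit vector field $e$. Therefore $\hat F$ is the product of the line $\RR e$ with a Lagrangian mean curvature flow $F'$ in $(\CC e)^{\perp}\cong\CC^{n-1}$.

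The angle $\theta$ is constant along the line, because $\langle\nabla\theta,e\rangle=\langle\bH,Je\rangle=\Delta\langle Je,\bx\rangle=0$. So $F'$ inherits the properties of Definition \ref{def-adm} from $\hat F$, and it is non-flat. By induction, some backward limit of $F'$ is a soliton. Its product with $\RR e$ is a soliton in $\CC^n$ which is a backward limit of $\hat F$, and hence of $F$.
\end{proof}

\subsection{Closed Lagrangians}

The following statement contains Theorem \ref{theo-main}.

\begin{theo}\label{theo-blow-up}
Let $F:L\times[0,T)\to X$ be a Hamiltonian Lagrangian mean curvature flow of a closed connected manifold, where $T<+\infty$ or $\kappa\leq0$. Assume that $F(\cdot,0)$ is rational, or that $L$ is the $2$-sphere. Let $(p_i,t_i)$ be any sequence along which $|A|\to+\infty$. Then, after passing to a subsequence, there are points $(p_i',t_i')$ with
$$0\leq t_i-t_i'\to0,\qquad\dist_X\big(F(p_i,t_i),F(p_i',t_i')\big)\to0,\qquad|A|(p_i',t_i')\to+\infty,$$
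such that the flows rescaled by $|A|(p_i',t_i')$ and based at $(p_i',t_i')$ converge smoothly, on the time interval $(-\infty,0]$, to a non-flat admissible soliton.
\end{theo}

\begin{proof}
By \eqref{eq:ham} and the maximum principle, $|\theta|\leq e^{\kappa t}\sup_{L_0}|\theta|$, which is bounded under our assumptions. If $X$ is compact, we embed it isometrically in a Euclidean space, where $F$ becomes a mean curvature flow with a bounded forcing term. Since the volume of $L_t$ is non-increasing, the monotonicity formula then bounds the area ratios of $L_t$ at all scales $r\leq1$, uniformly in $t$. The same holds if $X=\CC^n$.

We carry out the point selection of Lemma \ref{lemma-select} at $(p_i,t_i)$, with constants $K_i\to+\infty$ such that $K_i/|A|(p_i,t_i)\to0$. This moves the points by $o(1)$ in space and in time. Let $Q_i\to+\infty$ be the values of $|A|$ at the new points. After rescaling by $Q_i$, a subsequence converges smoothly to a non-flat ancient Lagrangian flow $F_\infty$ in $\CC^n$, which satisfies conditions (1) and (2) of Definition \ref{def-adm}.

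\begin{claim}\label{claim-exact}
The flow $F_\infty$ is exact.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-exact}]
Let $\gamma$ be a loop in a time slice of $F_\infty$. It is the limit of loops $\gamma_i$ in time slices of $F$ whose lengths are $O(Q_i^{-1})$. By coning off the image of $\gamma_i$ in normal coordinates, we obtain a disc $D_i$ in $X$. Its symplectic area $a_i$ satisfies
$$Q_i^2a_i\to\frac12\int_{\gamma}\lambda.$$
In particular $a_i\to0$, and it is enough to show that $a_i=0$ for large $i$.

Assume that $F(\cdot,0)$ is rational. Since $\omega(\bH,\cdot)=-d\theta$ on $L_t$, the cylinder swept out by $\gamma_i$ under the flow has zero symplectic area. So $a_i$ is also the area of a disc bounded by $F(\gamma_i,0)$. The set of these areas is discrete and contains $0$, and thus $a_i=0$ for large $i$.

Assume now that $L$ is the $2$-sphere. The first homology of a surface is generated by simple loops, so we may take $\gamma$, and hence $\gamma_i$, to be simple. Then $\gamma_i$ bounds a disc in $L$, on which $\omega$ vanishes and whose area is at most that of $L_0$. Together with $D_i$, it forms an integral $2$-cycle in $X$ with symplectic area $a_i$ and uniformly bounded area. If $X=\CC^n$, this gives $a_i=0$. If $X$ is compact, the pairings of these cycles with a basis of $H^2(X;\RR)$ are bounded, so they represent only finitely many classes in $H_2(X;\RR)$. Then $(a_i)$ takes finitely many values, and again $a_i=0$ for large $i$.
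\end{proof}

By Claim \ref{claim-exact}, $F_\infty$ is admissible. Theorem \ref{theo-ancient} provides a sequence of points $q^k$ of $F_\infty$ which generates a non-flat admissible soliton. For fixed $k$, the point $q^k$ is the limit, after rescaling by $Q_i$, of points $q^k_i$ of $F$. These are not later than $t_i$, their distance in space and time from $(p_i,t_i)$ tends to $0$, and $|A|(q_i^k)\to+\infty$. A diagonal sequence $q^k_{i(k)}$, with $i(k)$ increasing fast enough, has all the required properties.
\end{proof}

\begin{thebibliography}{LSS24}

\bibitem[Alt91]{Alt}
S.~J. Altschuler, \emph{Singularities of the curve shrinking flow for space curves}, J. Differential Geom. \textbf{34} (1991).

\bibitem[Ang91]{Ang}
S.~Angenent, \emph{On the formation of singularities in the curve shortening flow}, J. Differential Geom. \textbf{33} (1991).

\bibitem[BHL24]{Bal-Ho-Lee}
J.~Baldauf, P.~T. Ho and T.-K. Lee, \emph{Parabolic frequency for the mean curvature flow}, Int. Math. Res. Not. (2024).

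\bibitem[Ber20]{Ber}
J.~Bernstein, \emph{Asymptotic structure of almost eigenfunctions of drift Laplacians on conical ends}, Amer. J. Math. \textbf{142} (2020).

\bibitem[CG04]{Cie-Gol}
K.~Cieliebak and E.~Goldstein, \emph{A note on the mean curvature, Maslov class and symplectic area of Lagrangian immersions}, J. Symplectic Geom. \textbf{2} (2004).

\bibitem[CM20]{Col-Min}
T.~H. Colding and W.~P. Minicozzi II, \emph{Complexity of parabolic systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{132} (2020).

\bibitem[DS23]{Der-Sch}
A.~Deruelle and F.~Schulze, \emph{A relative entropy and a unique continuation result for Ricci expanders}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem[Eck04]{Eck}
K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem[GL86]{Gar-Lin}
N.~Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. \textbf{35} (1986).

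\bibitem[Ham95]{Ham}
R.~S. Hamilton, \emph{Harnack estimate for the mean curvature flow}, J. Differential Geom. \textbf{41} (1995).

\bibitem[Hui90]{Hui}
G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990).

\bibitem[Joy15]{Joy}
D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015).

\bibitem[JLT10]{Joy-Lee-Tsu}
D.~Joyce, Y.-I. Lee and M.-P. Tsui, \emph{Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. \textbf{84} (2010).

\bibitem[LLS21]{Lam-Lot-Sch}
B.~Lambert, J.~D. Lotay and F.~Schulze, \emph{Ancient solutions in Lagrangian mean curvature flow}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021).

\bibitem[Law89]{Law}
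G.~Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).

\bibitem[LSS22]{LSS-Neck}
J.~D. Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

\bibitem[LSS24]{LSS-Anc}
J.~D. Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{140} (2024).

\bibitem[MW22]{Mad-Woo}
J.~Madnick and A.~Wood, \emph{Cohomogeneity-one Lagrangian mean curvature flow}, arXiv:2208.01574.

\bibitem[Nev07]{Nev-Zer}
A.~Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007).

\bibitem[Nev13]{Nev-Fin}
A.~Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. (2) \textbf{177} (2013).

\bibitem[Poo96]{Poo}
C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations \textbf{21} (1996).

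\bibitem[Smo96]{Smo-Can}
K.~Smoczyk, \emph{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005.

\bibitem[Smo12]{Smo-Sur}
K.~Smoczyk, \emph{Mean curvature flow in higher codimension: introduction and survey}, in Global differential geometry, Springer Proc. Math. \textbf{17}, 2012.

\bibitem[TY02]{Tho-Yau}
R.~P. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[Wan01]{Wan}
M.-T. Wang, \emph{Mean curvature flow of surfaces in Einstein four-manifolds}, J. Differential Geom. \textbf{57} (2001).

\bibitem[Woo19]{Woo}
A.~Wood, \emph{Singularities of equivariant Lagrangian mean curvature flow}, arXiv:1910.06122.

\end{thebibliography}

\end{document}
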